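\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\hull}{hull}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rhat}{\hat{\R}}
\newcommand{\sinfty}{S^2_\infty}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tM}{\tilde M}
\newcommand{\tE}{\tilde E}
\newcommand{\tK}{\tilde K}
\newcommand{\tS}{\tilde S}

\begin{document}
\title[Planes in degenerate and acylindrical manifolds]
{Geodesic Planes in Hyperbolic 3-manifolds:\\
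Degenerate and acylindrical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geodesic plane is closed or dense in a complete hyperbolic
$3$-manifold whose fundamental group is finitely generated and whose limit set
is the whole sphere. The same holds in the interior of the convex core at every
point of the compact deformation space $\AH(M)$ of an acylindrical manifold.
Neither statement assumes geometric finiteness, bounded geometry, or the absence
of cusps. The main step is to show that a geodesic half-plane cannot be confined
to an end which has no conformal boundary.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The subject of this paper is the extent to which the rigidity of closed
hyperbolic $3$-manifolds persists when the volume is infinite. A
\emph{geodesic plane} in a hyperbolic $3$-manifold is the image of a totally
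geodesic $\hy^2\subset\hy^3$. Individual geodesics can have very complicated
closures, but Ratner \cite{Ra} and Shah \cite{Sh} showed that planes cannot:

\begin{theorem}[Planes In Finite Volume]\label{finite volume}
In a complete hyperbolic $3$-manifold of finite volume, every geodesic plane is
closed or dense.
\end{theorem}

We will extend this to two large classes of manifolds. All our manifolds are
orientable.

\begin{theorem}[Planes When The Limit Set Is The Sphere]\label{first kind}
Let $N$ be a complete hyperbolic $3$-manifold whose fundamental group is finitely
generated and whose limit set is all of $\sinfty$. Then every geodesic plane in
$N$ is closed or dense. The union of any infinite family of geodesic planes is
dense.
\end{theorem}

This applies to doubly degenerate surface groups, among them the infinite cyclic
covers of manifolds which fiber over the circle. It applies equally to manifolds
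with compressible ends, such as totally degenerate handlebodies.

When there is a domain of discontinuity, the place to look is the interior $N^*$
of the convex core.

\begin{theorem}[Planes Throughout AH(Acylindrical)]\label{acylindrical}
Let $M$ be a compact acylindrical $3$-manifold, and let $N$ be any point of
$\AH(M)$. Then every geodesic plane which meets $N^*$ meets it in a closed or a
dense subset. The union of any infinite family of such planes is dense in $N^*$.
\end{theorem}

Both are cases of theorem \ref{main} below.

Thurston's theorem \cite{Th1} that $\AH(M)$ is compact for acylindrical $M$ is
what remains of Mostow rigidity when $M$ has boundary. McMullen, Mohammadi and Oh
discovered that the same hypothesis preserves theorem \ref{finite volume}. They
treated manifolds whose convex core is compact with geodesic boundary
\cite{MMO1}, and then all convex cocompact acylindrical manifolds \cite{MMO2}.
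Benoist and Oh \cite{BO} extended the dichotomy to geometrically finite
acylindrical manifolds. Lee and Oh \cite{LO} obtained analogues in higher
dimensions; see Miller \cite{Mi} for recent work and further references.

All of this concerns geometrically finite manifolds. On the boundary of
$\AH(M)$ these are the exception, since the typical limit supplied by Thurston's
theorem has degenerate ends. As far as we know, the dichotomy has not been
established before for geometrically infinite manifolds of infinite volume.

Some hypothesis on the conformal boundary is needed. There are quasi-Fuchsian
manifolds in which the closure of a plane is as complicated as the closure of a
geodesic on a surface \cite{MMO1}. It is also necessary to work inside $N^*$,
since a plane can be closed there without being closed in $N$ \cite{Zh}.

The dynamical part of the proof is the minimal set argument of Margulis
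\cite{Mar}, in the form adapted to infinite volume in \cite{MMO1,MMO2}. We give
it in full in \S\ref{horocycles}, because we need it without geometric
finiteness. It requires horocycles which return to a compact set at every scale
of time. In a geometrically infinite manifold, the difficulty is that a plane
might disappear into the ends without providing any.

The new ingredient, theorem \ref{no half-planes}, is that not even a half-plane
can do this. Its proof compares a flux with the area of the surfaces which sweep
out a degenerate end, in the spirit of Thurston's approach to the Ahlfors
measure conjecture \cite{Th2}. It uses tameness, but it does not use ending
laminations or any model for the geometry of the end.

\section{Circles and ends}

Throughout, $N=\hy^3/\Gamma$, where $\Gamma\subset G=\PSL_2(\C)$ is discrete,
torsion-free and finitely generated, and $\pi:\hy^3\to N$ is the projection. The
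limit set is $\Lambda$, and its complement in $\sinfty$ is $\Omega$. We assume
that $\Lambda$ is not contained in a circle, since otherwise $N^*$ is empty.

We identify a plane $P\subset\hy^3$ with its circle at infinity, and write $\cC$
for the space of circles. Let $\cC^*$ be the open set of circles such that both
complementary open disks meet $\Lambda$. These correspond to the planes which
meet the interior of $\hull(\Lambda)$. A \emph{half-plane} is either of the two
closed pieces into which a plane is cut by a geodesic.

The first assertion of the following theorem is due to Agol \cite{Ag1} and to
Calegari and Gabai \cite{CG}. The second, called analytic tameness, was deduced
from the first by Canary \cite{Ca1}, building on Thurston \cite{Th2} and Bonahon
\cite{Bon}.

\begin{theorem}[Ends Are Tame]\label{tame}
The manifold $N$ is homeomorphic to the interior of a compact $3$-manifold. Its
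convex core is exhausted by compact submanifolds $N_1\subset N_2\subset\cdots$
whose boundaries have uniformly bounded area. In particular, every compact subset
of $N^*$ lies in the interior of some $N_i$.
\end{theorem}

Choose a compact core $M\subset N^*$ such that each component $E$ of $N-M$ is a
product $S\times(0,\infty)$ over a component $S$ of $\partial M$. We call these
components the \emph{ends} of $N$. Cusps are not removed, so an end in this sense
may contain several rank one cusps.

The preimage $\tM=\pi^{-1}(M)$ is connected and accumulates exactly on
$\Lambda$. The components of $\hy^3-\tM$ are the \emph{lifts} of the ends. They
form a locally finite family, and their closures in $\hy^3$ are disjoint.

An end is \emph{flaring} if its lifts contain half-spaces, and \emph{narrow}
otherwise. The flaring ends are those which lead to some part of the conformal
boundary. A narrow end is either a rank two cusp, or is made up of degenerate
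ends and rank one cusps.

\begin{proposition}[Narrow Ends Lie In The Convex Core]\label{narrow in core}
Every narrow end is contained in $N^*$. All the ends are narrow if and only if
$\Omega$ is empty.
\end{proposition}
\begin{proof}
A point which is not interior to $\hull(\Lambda)$ lies in a closed half-space
which misses the interior of $\hull(\Lambda)$. This half-space misses $\tM$, so
it lies in a lift of an end, and that end is flaring. Conversely, if a half-space
misses $\tM$, its open disk at infinity misses $\Lambda$.
\end{proof}

We say that $N$ is \emph{acylindrical along its conformal boundary} if the
following two conditions hold for each component $S$ of $\partial M$ which bounds
a flaring end.
\begin{description}
\item[(a)] $S$ is incompressible in $M$.
\item[(b)] Every $\pi_1$-injective map
$(S^1\times I,\,S^1\times\partial I)\to(M,\partial M)$ with at least one boundary
circle on $S$ is homotopic, as a map of pairs, into $\partial M$.
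\end{description}
Nothing is required of the narrow ends. The main result of this paper is

\begin{theorem}[Invariant Sets Are Finite Or Everything]\label{main}
Suppose that $N$ is acylindrical along its conformal boundary, and let
$\cX\subset\cC$ be closed and $\Gamma$-invariant. Then either
$\cX\supset\cC^*$, or $\cX\cap\cC^*$ is discrete and consists of finitely many
$\Gamma$-orbits.
\end{theorem}

The hypothesis is vacuous when $\Omega$ is empty. It also holds when $N$ is
homotopy equivalent to a compact acylindrical manifold, because the core is then
homeomorphic to that manifold by Johannson's theorem \cite{Jo}.

To obtain theorems \ref{first kind} and \ref{acylindrical}, let $\cX$ be the
closure of the set of all lifts of a given family of planes meeting $N^*$. In the
first alternative the family is dense in $N^*$. In the second the family is
finite, and each member is closed in $N^*$. Indeed, the planes which meet a
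compact subset of the interior of $\hull(\Lambda)$ form a compact subset of
$\cC^*$, and only finitely many of them can belong to $\cX$.

\section{The geometry of half-planes}

Call a subset of $\hy^3$ a \emph{wall} if it is the union of two distinct
half-planes with the same edge. A plane is a special case.

\begin{proposition}[No Walls In Narrow Ends]\label{no walls}
If $E$ is narrow, then $\pi^{-1}(\bar E)$ contains no wall.
\end{proposition}
\begin{proof}
A wall cuts $\hy^3$ into two connected open sets, each containing a half-space.
A wall in $\pi^{-1}(\bar E)$ misses the interior of $\tM$, which is connected. So
one of the two open sets misses $\tM$, and lies in a lift of some end. The
closure of that lift contains the wall, so the end is $E$. Hence $E$ is flaring.
\end{proof}

\begin{theorem}[No Half-Planes In Narrow Ends]\label{no half-planes}
No half-plane is contained in a lift of a narrow end.
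\end{theorem}

The idea is as follows. Such a half-plane has to travel properly out the end. At
distance $t$ along it, its width is about $e^t$. If we thicken it by $me^{-t}$,
we obtain a slab whose cross-sections have area about $m$, however far out they
are taken. We will show that, for any $m$, half of this slab eventually embeds
in $N$. This is incompatible with theorem \ref{tame}.

The reason that the slab embeds is that two of its sheets can approach each other
only in two ways. If they are nearly parallel, then they are still a bounded
distance apart when traced back to the beginning, and properness leaves only
finitely many such pairs. If they cross, then either the line of intersection
runs back to the beginning of one of them, or they contain a wall.

\begin{proof}
Suppose that a half-plane $Q$ of the plane $P$ lies in a lift $\tE$ of a narrow
end $E$.

\medskip\noindent\emph{Choosing a smaller half-plane.}
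Consider points $q_n\in Q$ whose distance from the edge of $Q$ tends to infinity.
If the points $\pi(q_n)$ stayed in a compact set, suitable translates of $Q$
would converge to an entire plane in $\pi^{-1}(\bar E)$, contrary to
\ref{no walls}. Therefore $\pi$ is proper on any half-plane of $P$ whose arc at
infinity lies in the interior of the arc of $Q$.

It follows that the stabilizer $\Gamma_P$ of $P$ has no limit point in the
interior of the arc of $Q$. Since $\Gamma_P$ is discrete and torsion-free, a
small enough half-plane there is disjoint from all its other
$\Gamma_P$-translates.

Use upper half-space coordinates $(x,y,z)$ with $P=\{y=0\}$, and put
$$Q_r=\{(x,0,z):x^2+z^2\le r^2\},\qquad o=(0,0,1).$$
We may arrange that $Q_4$ is the small half-plane just chosen. Thus:
\begin{description}
\item[(i)] $Q_4\subset\tE$, and $\pi$ is proper on $Q_4$. In particular, only
finitely many translates $\gamma Q_4$ meet any given ball.
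\item[(ii)] If $\gamma P=P$ and $\gamma\ne1$, then
$\gamma Q_4\cap Q_4=\emptyset$.
\end{description}
Fix $m\ge1$. We will use a height $z_0$ with $0<z_0\le\min(e^{-2},1/(2m))$.

\begin{lemma}[Close Sheets Are Finite In Number]\label{close sheets}
There is a finite set $F\subset\Gamma$, depending on $m$ but not on $z_0$, with
the following property. Suppose that $p=(x,0,z)$ and $p'=(x',0,z')$ satisfy
$$|x|,|x'|\le1,\qquad z'\le z\le z_0,\qquad d(p,\gamma p')\le2mz.$$
Then either $\gamma=1$, or $\gamma\in F$ and $\gamma P\ne P$.
\end{lemma}

\begin{proof}[Proof of lemma]
Put $t=\log(1/z)\ge2$. Then $d(o,p)\le t+1$ and $d(p,\gamma p')\le1$. The disks
in $P$ of radius $t$ about $p$ and $p'$ are contained in $Q_2$, since their
points have first coordinate in $[-3/2,3/2]$ and height at most $1$.

If $\gamma P=P$, it follows that $p\in Q_4\cap\gamma Q_4$, so $\gamma=1$ by (ii).
Assume from now on that $\gamma P\neq P$. By (i), it suffices to show that
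$\gamma Q_4$ or $\gamma^{-1}Q_4$ passes within a distance of $o$ which depends
only on $m$.

A point of $\gamma P$ within distance $R$ of $o$ is within $R+t+2$ of
$\gamma p'$, hence within $R+2$ of $\gamma Q_4$. So we have:
\begin{equation}\label{trace back}
d(o,\gamma P)\le R\quad\text{implies}\quad d(o,\gamma Q_4)\le 2R+2.
\end{equation}

Suppose first that $\gamma P$ misses the closed disk in $P$ of radius $1$ about
$p$. Let $f$ be the hyperbolic sine of the signed distance to $\gamma P$. Along
the geodesic from $p$ through $o$, parametrized by arc length $\tau$, it has the
form $a\cosh\tau+b\sinh\tau$, where $|a|\le\sinh(2mz)\le4mz$. It has no zero for
$|\tau|\le1$, so $|b|\le2|a|$. Hence
$$|f(o)|\le2|a|e^{t+1}\le 8em,$$
and \eqref{trace back} applies.

In the remaining case, $\ell=P\cap\gamma P$ is a geodesic which passes within $1$
of $p$ and within $2$ of $\gamma p'$. It therefore meets both $Q_2$ and
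$\gamma Q_2$.

We claim that $\ell$ is not contained in $Q_4\cap\gamma Q_4$. If it were, the
connected set $P-Q_4$ would lie on one side of $\ell$, so one of the two halves
of $P$ bounded by $\ell$ would lie in $Q_4$. Likewise one of the two halves of
$\gamma P$ would lie in $\gamma Q_4$. Together these would form a wall in
$\pi^{-1}(E)$, contrary to \ref{no walls}.

A geodesic of $P$ which meets $Q_2$ and is not contained in $Q_4$ has one
endpoint in $[-2,2]$ and the other outside $[-4,4]$. It thus passes within a
universal distance $R_0$ of $o$. If $\ell\not\subset Q_4$, this gives
$d(o,\gamma P)\le R_0$, and \eqref{trace back} applies again. If
$\ell\subset Q_4$, then $\ell\not\subset\gamma Q_4$, so $\ell$ passes within
$R_0$ of $\gamma o$. Then $d(o,\gamma^{-1}Q_4)\le R_0$.
\end{proof}

\noindent\emph{Embedding the slab.}
If $\gamma P\ne P$, the hyperbolic sine of the signed distance from $(x,0,z)$ to
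$\gamma P$ is
$$\frac{\alpha(x^2+z^2)+\beta x+\kappa}{z},$$
where the constants $\alpha,\beta,\kappa$ depend on $\gamma$ and are not all
zero. If this distance is at most $2mz\le1$, then
\begin{equation}\label{near a root}
|\alpha x^2+\beta x+\kappa|\le(4m+|\alpha|)z^2.
\end{equation}
Let $J\subset[-1,1]$ be a finite union of closed intervals, of total length $1$,
which avoids the roots of the finitely many polynomials arising in this way from
$F$. Choose $z_0$ so small that none of the inequalities \eqref{near a root} has
a solution with $x\in J$ and $z\le z_0$. Define the slab
$$T=\{(x,sz^2,z):x\in J,\ |s|\le m,\ 0<z\le z_0\}.$$

The point $(x,sz^2,z)$ is within $mz$ of $(x,0,z)$. Suppose that
$(x,sz^2,z)=\gamma(x',s'z'^2,z')$ for two points of $T$. Exchanging them if
necessary, we may assume $z'\le z$. Then the hypotheses of \ref{close sheets}
hold, and the choice of $J$ and $z_0$ excludes the second alternative. So
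$\gamma=1$. This shows that $\pi$ is injective on $T$.

\medskip\noindent\emph{Comparing areas.}
By (i), we may decrease $z_0$ so that $T$ misses $\tM$. Then $T\subset\tE$, and
$\pi(T)\subset N^*$ by \ref{narrow in core}. The image of the section $z=z_0$ of
$T$ is compact, so it lies in the interior of one of the submanifolds $N_i$ of
theorem \ref{tame}. For fixed $(x,s)$, the curve $z\mapsto\pi(x,sz^2,z)$ leaves
every compact set as $z\to0$. It must therefore meet $\partial N_i$.

Since $\pi$ is injective on $T$, we may regard $x$ and $s=y/z^2$ as functions on
$\pi(T)$. We have just seen that $(x,s)$ maps $\partial N_i\cap\pi(T)$ onto
$J\times[-m,m]$, a set of area $2m$. In the hyperbolic metric,
$$|dx|=z,\qquad |ds|\le\frac1z+2m,$$
so this map multiplies areas by at most $1+2mz\le2$. Thus $\partial N_i$ has area
at least $m$. As $m$ was arbitrary, this contradicts theorem \ref{tame}.
\end{proof}

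\section{Trees and horocycles}\label{horocycles}

Fix a compact neighborhood $K$ of $M$ in $N^*$, and let $\tK=\pi^{-1}(K)$. Any
plane which meets $\tK$ belongs to $\cC^*$. We say that $N$ \emph{branches} if
\begin{description}
\item[(a)] every plane of $\cC^*$ meets $\tM$, and
\item[(b)] there is a $\delta>0$ such that, for every plane $P$ and every
$p\in P\cap\tK$, the set $P\cap\tM$ accumulates at three points at infinity, any
two of which subtend an angle of at least $\delta$ at $p$.
\end{description}
The purpose of this section is to reduce theorem \ref{main} to branching and one
other simple condition.

We regard $g\in G$ as a frame. Its circle is $g(\Rhat)$, and its geodesic joins
$g(0)$ to $g(\infty)$. The following subgroups act on $\Gamma\backslash G$ on the
right:
\begin{gather*}
H=\PSL_2(\R),\qquad A=\{\zeta\mapsto\lambda\zeta:\lambda>0\},\\
U=\{u_t:\zeta\mapsto\zeta+t\}_{t\in\R},\qquad
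V=\{v_s:\zeta\mapsto\zeta+is\}_{s\in\R}.
\end{gather*}
The group $H$ contains $A$ and $U$, and it preserves the circle of a frame. The
group $AV$ normalizes $U$.

\begin{proposition}[Branching Gives Recurrence]\label{recurrence}
If $N$ branches, there are a compact $A$-invariant set
$W\subset\Gamma\backslash G$ and a constant $k>1$ with the following properties.
\begin{description}
\item[(a)] The circles of the frames in $W$ are precisely those of $\cC^*$. The
geodesics of these frames have their endpoints in $\Lambda$.
\item[(b)] For every $w\in W$ and $r>0$ there is a $t$ with $r/k\le|t|\le r$ and
$wu_t\in W$.
\end{description}
\end{proposition}

\begin{proof}
Choose $R$ so large that a broken geodesic with segments of length at least $R$
and angles at least $\delta/4$ is a quasigeodesic, with constants depending only
on $\delta$.

Given $p\in P\cap\tK$, there are three points of $P\cap\tM$ at distance greater
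than $R$ from $p$, in directions which differ by more than $\delta/2$. For any
pair $(P',p')$ near $(P,p)$, there are nearby points of $P'\cap\tK$ with the same
properties. The set of pairs $(P,p)$ with $p\in P\cap\tK$ is compact modulo
$\Gamma$. Hence there is an $L$ such that every such pair has three points of
$P\cap\tK$ at distances between $R$ and $L$, in directions which differ by more
than $\delta/2$.

Now we grow a trivalent tree in any plane $P$ of $\cC^*$. Start at a point of
$P\cap\tM$ and join it to three such points. At each new vertex, at most one of
the three available directions is within $\delta/4$ of the edge by which we
arrived. Continue along two of the others. Every line in the resulting tree is a
uniform quasigeodesic.

Let $\cZ$ be the compact set of endpoints of the tree on the circle of $P$. Any
point on a geodesic joining two points of $\cZ$ is a bounded distance from a
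vertex. The three branches at that vertex lead to three points of $\cZ$, and the
geodesics joining these in pairs pass a bounded distance from it. So there is a
constant $b$, independent of $P$, such that each point $q$ on a geodesic joining
two points of $\cZ$ satisfies:
\begin{enumerate}
\item $q$ is within distance $b$ of $P\cap\tK$;
\item $\cZ$ has three points, any two of which subtend an angle of at least $1/b$
at $q$.
\end{enumerate}

Call a closed subset $\cZ$ of a circle \emph{good} if it has at least two points
and satisfies (1) and (2). Let $W$ be the set of all $\Gamma g$ such that
$g(\Rhat)$ has a good subset containing $g(0)$ and $g(\infty)$. This set is
$A$-invariant. It is closed, because (1) and (2) pass to Hausdorff limits.
Condition (1) shows that it is compact and, together with the construction of the
trees, gives (a).

For (b), use $g$ as a coordinate, so that the good set $\cZ$ lies in $\Rhat$ and
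contains $0$ and $\infty$. Apply (2) at the point of height $r$ above $0$. One of
the three points is at an angle of at least $1/(2b)$ from both $0$ and $\infty$.
It is a number $t\in\cZ$ such that $|t|/r$ is bounded above and below in terms of
$b$. The frame $gu_t$ has the same circle as $g$, and its endpoints $t$ and
$\infty$ are in $\cZ$, so $\Gamma gu_t\in W$. Rescaling $r$ gives (b).
\end{proof}

Property (b) is the thickness condition of \cite{MMO1}. It is used through the
following observation.

\begin{lemma}[Polynomial Drift]\label{drift}
Let $q_n$ be nonconstant vector-valued polynomials of degree at most $2$ in a
real variable, whose coefficients tend to $0$. Let $w\in W$ and $\eta>0$. After
passing to a subsequence, there are numbers $t_n$ with $|t_n|\to\infty$ such that
\begin{enumerate}
\item the points $wu_{t_n}$ lie in $W$ and converge;
\item $q_n(t_n)$ converges to a nonzero vector of norm less than $\eta$;
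\item for $j=1,2$, the coefficient of $t^j$ in $q_n$ is $O(|t_n|^{-j})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $r_n\to\infty$ so that the larger of the coefficients of $\tau$ and
$\tau^2$ in $q_n(r_n\tau)$ has norm $1$. A subsequence of these polynomials
converges to a nonzero polynomial $q$ with $q(0)=0$. There is a $\tau_0>0$ such
that $0<|q(\tau)|<\eta$ whenever $0<|\tau|\le\tau_0$. Take $t_n$ from
\ref{recurrence}(b) with $r=\tau_0r_n$, and pass to a further subsequence.
\end{proof}

A \emph{crescent on} a circle $C$ is an open set of the form
$$g\bigl(\{\zeta\in\C:\Im\zeta\text{ lies strictly between $0$ and $s_1$}\}\bigr),$$
where $g(\Rhat)=C$ and $s_1\ne0$. It is connected, and its closure contains $C$.
It is swept out by the circles $g(\Rhat+is)$.

\begin{proposition}[Accumulation Sweeps Out A Crescent]\label{crescent}
Suppose that $N$ branches. Let $\cX\subset\cC$ be a closed $\Gamma$-invariant set
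which has a non-isolated point in $\cC^*$. Then the circles of $\cX$ cover a
crescent on some circle of $\cC^*$.
\end{proposition}

\begin{proof}
Let $X\subset\Gamma\backslash G$ consist of the frames whose circles lie in
$\cX$, and let $X'$ consist of those whose circles are non-isolated points of
$\cX$. Both are closed and $H$-invariant, and $X'$ meets $W$. Since $W$ is
compact, there is a set $Y$ which is minimal among the closed $U$-invariant
subsets of $X'$ that meet $W$. Thus
\begin{equation}\label{minimal}
\overline{yU}=Y\quad\text{for every }y\in Y\cap W.
\end{equation}

\medskip\noindent\emph{There is an $s_0\ne0$ with $Yv_{s_0}\subset X$.}
By \eqref{minimal}, it is enough to find one point $y\in Y\cap W$ with
$yv_{s_0}\in X$, since $V$ commutes with $U$.

Take any $y\in Y\cap W$. Its circle is not isolated in $\cX$, and
$i\,\mathfrak{sl}_2(\R)$ is a complement to the Lie algebra of $H$. So there are
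nonzero real matrices
$Z_n=\left(\begin{smallmatrix}a_n&b_n\\c_n&-a_n\end{smallmatrix}\right)\to0$
with $y\exp(iZ_n)\in X$. We have
$$u_{-t}Z_nu_t=\begin{pmatrix}a_n-c_nt&q_n(t)\\c_n&c_nt-a_n\end{pmatrix},
\qquad q_n(t)=b_n+2a_nt-c_nt^2.$$
If some $q_n$ is constant, then $\exp(iZ_n)=v_{b_n}$ and we are done. Otherwise
apply \ref{drift}. We get $yu_{t_n}\to y'\in Y\cap W$ and $q_n(t_n)\to s_0\neq0$,
while $c_nt_n\to0$. The points
$$y\exp(iZ_n)u_{t_n}=yu_{t_n}\exp(iu_{-t_n}Z_nu_{t_n})$$
lie in $X$ and converge to $y'v_{s_0}$.

\medskip\noindent\emph{The closed semigroup $\Sigma=\{g\in AV:Yg\subset Y\}$ has
nontrivial elements arbitrarily near $1$.}
By \eqref{minimal}, an element $g\in AV$ is in $\Sigma$ as soon as $yg\in Y$ for
one point $y\in Y\cap W$.

No point of $W$ has a periodic $U$-orbit. For if it did, the action of $A$ would
make the period arbitrarily small without leaving the compact set $W$. Now take
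$y_0\in Y\cap W$, and a sequence $|t_n|\to\infty$ for which the points
$y_0u_{t_n}$ lie in $W$ and converge to a point $y$. Write $y_0u_{t_n}=yg_n$ with
$g_n\to1$. Since $y_0U$ is not periodic, $g_n\notin U$ for large $n$. So we have
$$y\in Y\cap W,\qquad yg_n\in Y,\qquad
g_n=\begin{pmatrix}a_n&b_n\\c_n&d_n\end{pmatrix}\to1,\qquad g_n\notin U.$$
Consider the polynomials with values in $\C\times\R$ given by
$$q_n(t)=\Bigl(a_n-1-c_nt,\ \Im\bigl[(d_nt-b_n)(\bar a_n-\bar c_nt)\bigr]\Bigr).$$
Their coefficients tend to $0$.

If $q_n$ is constant and $n$ is large, then $c_n=0$ and $a_n$ is real. In that
case $g_n$ is the product of a nontrivial element of $AV$ near $1$ and an element
of $U$, and the first factor belongs to $\Sigma$. We may therefore assume that no
$q_n$ is constant.

Apply \ref{drift} to $y$ with a small $\eta$, to get a new sequence $t_n$. Put
$$\alpha_n=a_n-c_nt_n,\qquad \omega_n=\frac{d_nt_n-b_n}{\alpha_n},\qquad
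s_n=\Re\omega_n.$$
Then $q_n(t_n)=(\alpha_n-1,\ |\alpha_n|^2\Im\omega_n)$. So $\alpha_n\to\alpha$
and $\Im\omega_n\to\sigma$, where $(\alpha,\sigma)$ is near $(1,0)$ but not equal
to it. Moreover $\alpha$ is real. Indeed, $c_nt_n$ is bounded, $d_n\to1$, and
$\Im(d_n\bar c_n)=O(t_n^{-2})$, so $\Im(c_nt_n)\to0$. The matrices
$$u_{-t_n}g_nu_{s_n}=
\begin{pmatrix}\alpha_n&-i\alpha_n\Im\omega_n\\c_n&*\end{pmatrix}$$
have determinant $1$, so they converge to the transformation
$g:\zeta\mapsto\alpha^2(\zeta-i\sigma)$. This is a nontrivial element of $AV$, as
near to $1$ as we please. The points
$yg_nu_{s_n}=yu_{t_n}\cdot u_{-t_n}g_nu_{s_n}$ lie in $Y$, and they converge to
$y'g$ for some $y'\in Y\cap W$. Hence $g\in\Sigma$.

\medskip\noindent\emph{Conclusion.}
Taking limits of powers of these small elements, we see that $\Sigma$ contains a
nontrivial one-parameter semigroup $\Sigma_0$. Let
$$\mathcal S=\{s\in\R:Yv_s\subset X\}.$$
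This set contains $0$ and $s_0$. If $g\in\Sigma$ is the map
$\zeta\mapsto\lambda\zeta+i\sigma$, then $gv_s\in v_{\lambda s+\sigma}A$. Since
$X$ is $A$-invariant, $\mathcal S$ is invariant under $s\mapsto\lambda s+\sigma$.

If $\Sigma_0$ moves $0$ in this action, then $\mathcal S$ contains an interval
with one endpoint at $0$. If it fixes $0$, then $\Sigma_0\subset A$. For
$a\in\Sigma_0$, the set $Ya\subset Y$ is closed and $U$-invariant and meets $W$,
so $Ya=Y$. Therefore $A\subset\Sigma$, and $\mathcal S$ contains all positive
multiples of $s_0$. Once more $\mathcal S$ contains an interval with one endpoint
at $0$.

Take $\Gamma g\in Y\cap W$. Then $g(\Rhat)\in\cC^*$, and the circles
$g(\Rhat+is)$ for $s\in\mathcal S$ belong to $\cX$ and cover a crescent on it.
\end{proof}

To pass from a crescent to all of $\cC^*$, we use a theorem of Guivarc'h and
Raugi \cite{GR}; see also \cite{MS}. It applies because a discrete group whose
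limit set is not contained in a circle is Zariski dense in the real group $G$.

\begin{theorem}[Frame Flow Is Mixing]\label{mixing}
The action of $A$ on $\{\Gamma g:g(0),g(\infty)\in\Lambda\}$ is topologically
mixing.
\end{theorem}

The first part of the next proof follows \cite{MMO1}.

\begin{proposition}[Branching Gives The Dichotomy]\label{criterion}
Suppose that $N$ branches, and that every crescent on a circle of $\cC^*$ meets
$\Lambda$. Then the conclusion of theorem \ref{main} holds for $N$.
\end{proposition}

\begin{proof}
Suppose that $\cX$ has a non-isolated point in $\cC^*$. By \ref{crescent}, the
circles of $\cX$ cover an open set $O$ which meets $\Lambda$. Let
$a_t(\zeta)=e^{-t}\zeta$. By \ref{mixing} and Baire's theorem, there is a frame
$g_0$ with $g_0(0)\in O$ such that $\Gamma g_0a_t$ accumulates, as $t\to+\infty$,
on every frame with both endpoints in $\Lambda$.

Let $C\in\cX$ pass through $g_0(0)$. As $t\to+\infty$, the circles
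$a_t^{-1}g_0^{-1}(C)$ converge to the tangent line $e^{i\theta}\Rhat$ of
$g_0^{-1}(C)$ at $0$. If $\gamma_ng_0a_{t_n}\to g$ with $t_n\to+\infty$, it
follows that $\gamma_nC\to g(e^{i\theta}\Rhat)$. Every circle which meets
$\Lambda$ in at least two points can be written as $g(e^{i\theta}\Rhat)$ with
$g(0),g(\infty)\in\Lambda$. By \ref{recurrence}(a) this includes every circle of
$\cC^*$. Hence $\cX\supset\cC^*$.

Otherwise $\cX\cap\cC^*$ is discrete. Choose a compact subset of $\tM$ which
projects onto $M$. The planes meeting it form a compact subset of $\cC^*$, which
meets every $\Gamma$-orbit in $\cC^*$ because $N$ branches. Only finitely many of
these planes belong to $\cX$, so $\cX\cap\cC^*$ consists of finitely many orbits.
\end{proof}

\section{Planes are closed or dense when the limit set is the sphere}
\label{no boundary}

We can now finish the case that $\Omega$ is empty. The general case will follow
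the same pattern.

All the ends are narrow, by \ref{narrow in core}. A half-plane which missed $\tM$
would lie in a lift of an end, and this is ruled out by \ref{no half-planes}. So
every half-plane meets $\tM$. Consequently, for any plane $P$, the set $P\cap\tM$
accumulates at every point of the circle of $P$. Thus $N$ branches, with
$\delta=2\pi/3$.

Every crescent meets $\Lambda=\sinfty$, so \ref{criterion} applies. Since
$\cC^*=\cC$ and $N^*=N$, this proves theorem \ref{first kind}. \qed

\section{Holes in the limit set}

When $\Omega$ is not empty, some half-planes do escape through the flaring ends.
We need to know that they occupy little enough of each circle to leave room for
branching. In this section $N$ is acylindrical along its conformal boundary, and
$\tE$ is a lift of a flaring end $E$. We write $\tS$ for its boundary, $S$ for
the image of $\tS$ in $\partial M$, and $\Phi$ for the stabilizer of $\tE$. Then
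$\Phi\cong\pi_1(S)$ acts cocompactly on $\tS$. The genus of $S$ is at least two,
since a torus in $\partial M$ bounds a cusp.

\begin{proposition}[Stabilizers Meet Trivially]\label{malnormal}
If $\tE'\ne\tE$ is a lift of any end, with stabilizer $\Phi'$, then
$\Phi\cap\Phi'$ is trivial.
\end{proposition}
\begin{proof}
Suppose $1\neq\gamma\in\Phi\cap\Phi'$. Join $\tS$ to the boundary $\tS'$ of
$\tE'$ by a path in $\tM$. Connect the ends of this path to the ends of its
$\gamma$-translate by paths in $\tS$ and $\tS'$. The resulting quadrilateral
bounds a singular disk in $\tM$, which projects to a $\pi_1$-injective cylinder
with one end on $S$. Any homotopy of pairs lifts, and the lift keeps two opposite
sides on the distinct components $\tS$ and $\tS'$ of $\partial\tM$. So the
cylinder is not homotopic into $\partial M$, contrary to hypothesis.
\end{proof}

We will use the covering theorem of Thurston \cite{Th2} and Canary \cite{Ca2}, in
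the following form.

\begin{theorem}[Degenerate Ends Cover Finitely]\label{covering}
Let $N$ have infinite volume, and let $\hat N\to N$ be a covering with
$\pi_1(\hat N)$ finitely generated. An end of $\hat N$ which contains no cusp
either is convex cocompact, that is, compactified by a closed component of the
conformal boundary, or has a neighborhood on which the covering is
finite-to-one.
\end{theorem}

The manifold $\hy^3/\Phi$ is homeomorphic to $S\times\R$. The surface $\tS/\Phi$
divides it into a copy of $E$ and another product end, which we call the
\emph{inner end}. The next fact is familiar from the theory of the skinning map;
compare \cite{Ke}.

\begin{proposition}[Inner End Is Convex Cocompact]\label{inner end}
The inner end of $\hy^3/\Phi$ is convex cocompact.
\end{proposition}
\begin{proof}
Suppose that $\gamma\in\Phi$ is parabolic. A small horoball at its fixed point
misses $\tM$, so it lies in a lift of an end, and $\gamma$ preserves this lift.
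By \ref{malnormal} the lift is $\tE$. Thus the inner end contains no cusp.

If it is not convex cocompact, then by \ref{covering} it has a neighborhood on
which the projection to $N$ is finite-to-one. Some smaller neighborhood then
projects into $N-M$. For otherwise there would be points exiting the inner end
and projecting into $M$, and at a bounded distance from them we would find
infinitely many preimages of a single point of $M$.

Take this smaller neighborhood to be a product. Its preimage in $\hy^3$ is
connected and $\Phi$-invariant, and it misses both $\tM$ and $\tE$. So $\Phi$
preserves a lift other than $\tE$, contrary to \ref{malnormal}.
\end{proof}

Let $\Omega'\subset\sinfty$ be the preimage of the closed surface which
compactifies the inner end. It is a connected $\Phi$-invariant open set, and
$\Phi$ acts cocompactly on $(\hy^3-\tE)\cup\Omega'$. Define the \emph{hole} of
$\tE$ to be the compact set
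$$B=\sinfty-\Omega'.$$
If $N$ is convex cocompact, the holes are the closed disks of a Sierpi\'nski
carpet. In general a hole may contain many components of $\Omega$, together with
parts of $\Lambda$ which come from degenerate ends.

\begin{proposition}[Holes Are Disjoint And Shrink]\label{holes}
The holes have the following properties.
\begin{description}
\item[(a)] Every accumulation point of $\tE$ on $\sinfty$ lies in its hole.
\item[(b)] $\Omega$ is the union of the interiors of the holes.
\item[(c)] No circle of $\cC^*$ is contained in a hole.
\item[(d)] The holes of distinct lifts are disjoint.
\item[(e)] For each $\epsilon>0$, only finitely many holes have spherical
diameter greater than $\epsilon$.
\end{description}
\end{proposition}

\begin{proof}
Each point of $\Omega'$ has a neighborhood in the closed ball which misses $\tE$.
This is (a).

By cocompactness, $\hy^3-\tE$ accumulates only on the closure of $\Omega'$. Since
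it contains $\tM$, the interior of $B$ misses $\Lambda$. Conversely, a point of
$\Omega$ lies in the open disk at infinity of a half-space missing $\tM$. This
half-space is in a lift of a flaring end, so the disk is in a hole by (a). This
proves (b).

Since $\Omega'$ is connected, a circle contained in $B$ bounds an open disk
contained in $B$. That disk misses $\Lambda$ by (b), which gives (c).

The set $\hull(B)-\tE$ is closed in $(\hy^3-\tE)\cup\Omega'$, so it is compact
modulo $\Phi$. Therefore $\hull(B)$ lies within a bounded distance of $\tE$. The
bound is uniform, as there are only finitely many ends. The hull of a set of
diameter greater than $\epsilon$ meets a fixed compact subset of $\hy^3$. So (e)
follows from the local finiteness of the lifts.

Finally, suppose that the holes of $\tE$ and $\tE'\ne\tE$ have a common point. A
geodesic ray to this point stays a bounded distance from both hulls, hence from
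both $\tE$ and $\tE'$. As these sets are disjoint, the ray stays a bounded
distance from both $\tS$ and $\tS'$. Fix a base point $o\in\hy^3$. There are then
distinct elements $\phi_n\in\Phi$, and elements $\phi_n'\in\Phi'$, for which
$d(\phi_no,\phi_n'o)$ is bounded. By discreteness
$\phi_n^{-1}\phi_n'=\phi_l^{-1}\phi_l'$ for some $n\ne l$. Then
$\phi_l\phi_n^{-1}$ is a nontrivial element of $\Phi\cap\Phi'$, contrary to
\ref{malnormal}. This proves (d).
\end{proof}

\section{Proof that planes are closed or dense}

We are ready to prove theorem \ref{main} in general, by checking the two
hypotheses of \ref{criterion}.

Call a closed arc of a circle \emph{free} if it is not contained in a hole. Call
a point of a circle $C$ \emph{free} if no hole contains a neighborhood of it in
$C$. The holes are closed and disjoint, so an arc or circle without free points
is contained in a single hole. Thus every free arc contains a free point and, by
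\ref{holes}(c), so does every circle of $\cC^*$.

No free point is isolated among the free points of its circle. If it were, the
arcs on its two sides would each lie in a hole. Both holes would contain the
point, so they would coincide, and the point would not be free. Hence every
circle of $\cC^*$ has infinitely many free points.

A half-plane whose arc at infinity is free must meet $\tM$. For otherwise it lies
in a lift of an end. That end is flaring by \ref{no half-planes}, and then the
arc lies in a hole by \ref{holes}(a). It follows that
\begin{equation}\label{accumulates}
P\cap\tM\ \text{accumulates at every free point of the circle of }P.
\end{equation}
In particular, every plane of $\cC^*$ meets $\tM$.

It remains to find the angle $\delta$. By \ref{holes}(e), if a sequence of arcs
contained in holes converges to a nondegenerate arc, then the limit is contained
in a hole. So freeness of arcs is an open condition.

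Given $p\in P\cap\tK$, choose three disjoint closed arcs around three free points
of the circle of $P$. For every pair $(P',p')$ close to $(P,p)$, the
corresponding arcs of the circle of $P'$ are free. They contain free points, and
the angles which these subtend at $p'$ are bounded below. The set of pairs is
compact modulo $\Gamma$, so one lower bound $\delta$ serves for all of them. By
\eqref{accumulates}, $N$ branches.

Finally, suppose that a crescent on a circle $C$ misses $\Lambda$. It is
connected, so by \ref{holes}(b) and (d) it lies in a single hole. That hole is
closed, so it contains $C$, and $C\notin\cC^*$ by \ref{holes}(c).

Both hypotheses of \ref{criterion} hold. This completes the proof of theorem
\ref{main}, and with it the proof of theorem \ref{acylindrical}. \qed

\medskip
The argument also describes the planes which are not dense.

\begin{corollary}[Closed Planes Come From Fuchsian Subgroups]\label{closed planes}
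Suppose that $N$ is acylindrical along its conformal boundary. Let $P$ be a plane
of $\cC^*$ whose image is not dense in $N^*$. Then the stabilizer $\Gamma_P$ is
non-elementary, and if $\Omega$ is empty its limit set is the whole circle of
$P$. There are only countably many such planes.
\end{corollary}
\begin{proof}
By \ref{main}, only finitely many translates of $P$ meet any compact subset of
$\tM$. Hence $\Gamma_P$ acts cocompactly on $P\cap\tM$. By \eqref{accumulates},
its limit set contains every free point. There are infinitely many free points,
and when $\Omega$ is empty every point is free. The circle of $P$ is then
determined by three fixed points of elements of $\Gamma$, so there are countably
many possibilities.
\end{proof}

\begin{remark}
In particular, if no non-elementary subgroup of $\Gamma$ preserves a circle, then
every plane meeting $N^*$ is dense in it. For example, the group of the Weeks
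manifold has no nontrivial element of real trace \cite[\S5.3]{MR}, and a finite
cover of this manifold fibers over the circle \cite{Ag2}. The corresponding
infinite cyclic cover has infinite volume, and every one of its geodesic planes
is dense.

Theorem \ref{main} says nothing about a manifold in which an essential cylinder
runs from the conformal boundary to a degenerate end. The simplest case is a
singly degenerate surface group. Theorem \ref{no half-planes} still applies to
the degenerate end, but proposition \ref{inner end} fails, and we do not know
whether such a manifold branches.
\end{remark}

\end{document}
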